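\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{asp}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\EE{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\un{\mathbf{1}}
\newcommand\cG{\mathcal{G}}
\newcommand\cP{\mathcal{P}}
\newcommand\eps{\varepsilon}
\newcommand\negl{\mathrm{negl}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cov}{cov}

\begin{document}
\title[Exponents for long-range Gaussian FPP]{Fluctuation exponents for directed Gaussian first passage percolation with long-range correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

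\begin{abstract}
We study directed first passage percolation in a planar Gaussian environment with independent smooth rows, whose covariance along a row decays like $|x|^{-\alpha}$. For every $\alpha>0$, we prove that over a distance $n$ the passage time has variance $n^{2\chi+o(1)}$ and the midpoint of the geodesic has variance $n^{2\xi+o(1)}$, where
$$\chi=\max\Big(\frac13,\frac{2-\alpha}{4+\alpha}\Big),\qquad \xi=\max\Big(\frac23,\frac{3}{4+\alpha}\Big).$$
Thus the Kardar--Parisi--Zhang exponents hold exactly when $\alpha\geq1/2$, and below this threshold the exponents vary continuously. This proves, for this model, the phase diagram predicted by Kardar, Nattermann, and Medina, Hwa, Kardar and Zhang. The proof uses no exact solution and no unproved hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{The models}

\paragraph{\bf Classical FPP}
In first passage percolation (FPP), every path has a random cost, and the passage time between two points is the least cost of a path joining them. Over a distance $n$, this time should fluctuate by $n^\chi$, and the optimal path should wander by $n^\xi$. Finding these exponents is a central problem of the subject \cite{ADH}. For planar environments with short-range dependence, the expected values are the Kardar--Parisi--Zhang (KPZ) exponents $\chi=1/3$ and $\xi=2/3$. They have been proved for exactly solvable directed models, for instance in \cite{Joh,CG,BCS}. For general i.i.d.\ weights, the classical variance bounds are $O(n)$ \cite{Kes} and $O(n/\log n)$ \cite{BKS}.
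\medskip

\paragraph{\bf Gaussian FPP}
In the model of Dewan and Gayet \cite{DG}, the cost of a path is the integral along it of a function of a smooth Gaussian field. The covariance of the field is a free parameter, so a second question arises: how do the exponents depend on the decay of correlations?

We answer both questions for the directed planar version of this model. Paths advance by one row at each step. Length is replaced by its second-order expansion around the direction of travel, and terms common to all paths are dropped.

\begin{defn}
Let $f=(f_k)_{k\in\ZZ}$ be independent copies of a smooth centered stationary Gaussian process on $\RR$, with covariance $\kappa(x-y)$. The \emph{cost} of a path $\gamma=(\gamma_i,\dots,\gamma_j)\in\RR^{j-i+1}$ is
$$H(\gamma)=H_f(\gamma):=\frac12\sum_{k=i+1}^{j}(\gamma_k-\gamma_{k-1})^2+\sum_{k=i+1}^{j-1}f_k(\gamma_k).$$
The \emph{passage time} $T_{i,j}(x,y)$ is the minimum of $H$ over paths with $\gamma_i=x$ and $\gamma_j=y$. A minimizer is a \emph{geodesic} from $(i,x)$ to $(j,y)$. We write $T_n:=T_{0,n}(0,0)$.
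\end{defn}

This is also the zero-temperature directed polymer in a Gaussian environment, and the variational problem which solves the inviscid Burgers equation with Gaussian kicks \cite{Bak,BK}.

\subsection{Previous results}
Our starting point is the work of Dewan \cite{Dew} on the undirected model. For fields whose correlations decay faster than exponentially, he bounds the variance below by a constant and above by $n$ times a power of $\log n$. He asks what happens under polynomial decay. For isotropic fields of finite range, Basu, Sidoravicius and Sly \cite{BSS} proved the bound $n^{1-\eps}$ in the plane, for some $\eps>0$, and Armstrong and Bou-Rabee \cite{AB} proved it in all dimensions.

For directed paths with $\kappa(x)\asymp|x|^{-\alpha}$, the exponents were predicted by Kardar \cite{Kar}, Nattermann \cite{Nat}, and Medina, Hwa, Kardar and Zhang \cite{MHKZ}. A displacement $W$ costs $W^2/n$ and gains $(nW^{-\alpha})^{1/2}$ from the large-scale part of the field. These balance at $W=n^{3/(4+\alpha)}$. The prediction is that this value is exact when it exceeds $n^{2/3}$, that is when $\alpha<1/2$, and that the KPZ exponents hold otherwise. Other heuristics gave different exponents, with a transition at the integrability threshold $\alpha=1$ \cite{Zha,HF}.

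For Brownian polymers in such an environment with $\alpha<1$, Lacoin \cite{Lac} proved $3/(4+\alpha)\leq\xi\leq3/4$; see also \cite{Mej}. Dembin, Elboim and Peled \cite{DEP} determined the exponents when the rows are fractional Brownian motions, which formally corresponds to $\alpha<0$. For $\alpha>0$, the cost of a fixed path has variance of order $n$, much more than $n^{2\chi}$. A sharp upper bound therefore has to show that minimization suppresses the effect of the small scales.

\section{Main results}
\subsection{Definitions and Assumptions}

\begin{asp}[Decay with exponent $\alpha>0$]\label{a:basic}
The covariance is smooth and of the form $\kappa(x)=K(x^2)$, where $K\in C^2([0,\infty))$ tends to $0$ at infinity and
$$0<K''(s)\leq C(1+s)^{-2-\alpha/2}.$$
If $\alpha<1$, we also require $K''(s)\geq c(1+s)^{-2-\alpha/2}$.
\end{asp}

\begin{rem}
The kernel $(1+x^2)^{-\alpha/2}$ satisfies the assumption for each $\alpha>0$. The Bargmann--Fock kernel $e^{-x^2/2}$ satisfies it with $\alpha=1$.
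\end{rem}

\begin{defn}
We set
$$\xi_\alpha:=\max\Big(\frac23,\frac3{4+\alpha}\Big),\qquad \chi_\alpha:=2\xi_\alpha-1=\max\Big(\frac13,\frac{2-\alpha}{4+\alpha}\Big).$$
\end{defn}

\paragraph{\bf Notations}
The assumption for some $\alpha>1$ implies it for $\alpha=1$, with the same exponents. So we take $\alpha\leq1$ in all proofs. We write
$$\sigma(x):=-\kappa'(x)=x\,u(x),\qquad u(x):=-2K'(x^2).$$
On $[0,\infty)$, the functions $\kappa$ and $u$ are positive and decreasing, and
\begin{equation}\label{e:kernel}
\kappa(x)\leq C(1+x)^{-\alpha},\qquad u(x)\leq C(1+x)^{-2-\alpha},\qquad u(0)-u(x)\geq c\min(x,1)^2 .
\end{equation}
If $\alpha<1$, then also $u(x)\geq c(1+x)^{-2-\alpha}$.

The integer $n$ is always large. We put $L:=3\log n$ and $\nabla\gamma_k:=\gamma_k-\gamma_{k-1}$, and we let
$$g(t,k):=\min(t,k)\,(n-\max(t,k))/n$$
be the Green function of $\{0,\dots,n\}$. The norm of $L^p(\PP)$ is $\|\cdot\|_p$. Constants $c,C>0$ may depend on $\kappa$ and on fixed exponents such as $\eps$ and $p$. A quantity is \emph{negligible}, written $\negl$, if it is $O(n^{-D})$ for every $D$, uniformly in all other parameters.

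\subsection{Statements}
Suppose that Assumption \ref{a:basic} holds, and let $\gamma$ be the almost surely unique geodesic from $(0,0)$ to $(n,0)$.

\begin{thm}\label{t:upper}
For all $p\geq1$ and $\eps>0$, there is $C$ such that for all $n\geq1$,
$$\|T_n-\EE T_n\|_p\leq Cn^{\chi_\alpha+\eps},\qquad \big\|\max_k|\gamma_k|\big\|_p\leq Cn^{\xi_\alpha+\eps}.$$
\end{thm}

\begin{thm}\label{t:lower}
For every $\eps>0$ and all large enough $n$,
$$\Var T_n\geq n^{2\chi_\alpha-\eps},\qquad \EE\gamma_{\lfloor n/2\rfloor}^2\geq n^{2\xi_\alpha-\eps}.$$
\end{thm}

\begin{cor}
The exponents exist, and
$$\lim_{n\to\infty}\frac{\log\Var T_n}{2\log n}=\chi_\alpha,\qquad \lim_{n\to\infty}\frac{\log\EE\gamma_{\lfloor n/2\rfloor}^2}{2\log n}=\xi_\alpha .$$
They equal $1/3$ and $2/3$ if and only if $\alpha\geq1/2$.
\end{cor}

The upper bound goes through the change in passage time when one endpoint is moved. That such increments govern the exponents is the heuristic of Huse, Henley and Fisher \cite{HHF}. It was made rigorous for solvable models in \cite{CG,BCS}, and used conditionally in \cite{AK}. Here we express the moments of an increment through the time that two geodesics spend at each distance $\ell$ from one another. We then show that this distance behaves like a nonnegative martingale, and we bound its diffusivity at scale $\ell$ from below. For $\alpha\geq1$ a one-step bound suffices. The main work is the case $\alpha<1$ (Lemma \ref{l:second}), where we need a bound that is sharp at all scales when $\alpha\leq1/2$.
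\medskip

\paragraph{\bf Open questions}
\begin{itemize}
\item Our theorems do not cover the undirected model of \cite{Dew}. For an isotropic planar field with covariance $|x|^{-a}$, integrating along the direction of travel suggests $\alpha=a-1$, hence a transition at $a=3/2$. The obstacle is that we use a sign which is lost when paths backtrack.
\item The same sign is lost in higher dimensions. Do the exponents found here for $\alpha<1/2$ hold in every dimension?
\item Can the factors $n^\eps$ be removed? We expect a logarithmic correction at $\alpha=1/2$.
\end{itemize}

\section{Proof of main results}
\subsection{Proof of the upper bound}
We first collect the auxiliary results. The two substantial ones, Propositions \ref{p:increment} and \ref{p:occupation}, are proved in Section \ref{s:aux}.

\subsubsection{Auxiliary results}
For $h\in\RR^{n+1}$, the sheared field $\tau_hf:=(f_k(\cdot+h_k))_k$ has the law of $f$, and
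\begin{equation}\label{e:shear}
H_f(\gamma+h)=H_{\tau_hf}(\gamma)+\sum_k\nabla\gamma_k\nabla h_k+\frac12\sum_k(\nabla h_k)^2.
\end{equation}
Taking $h$ affine shows that $T_{0,n}(x,y)-(y-x)^2/2n$ and the deviation of the geodesic from its chord are jointly stationary in $(x,y)$.

Suppose instead that $h_0=h_n=0$, and set $Y(\gamma):=\sum_{k=1}^{n-1}(2h_k-h_{k-1}-h_{k+1})\gamma_k$. Summation by parts gives, for paths from $(0,x)$ to $(n,0)$,
\begin{equation}\label{e:tilt}
H_f(\gamma)+sY(\gamma)=H_{\tau_{-sh}f}(\gamma+sh)+sxh_1-\frac{s^2}2\sum_k(\nabla h_k)^2.
\end{equation}
The choice $h=g(\cdot,k)$ gives $Y(\gamma)=\gamma_k$. Finally, every geodesic satisfies
\begin{equation}\label{e:EL}
\gamma_{k+1}-2\gamma_k+\gamma_{k-1}=f_k'(\gamma_k),\qquad 0<k<n.
\end{equation}

\begin{lem}\label{l:order}
For fixed endpoints, the geodesic is almost surely unique. If $x<y$, any geodesics $\gamma$ from $(0,x)$ and $\eta$ from $(0,y)$ to $(n,0)$ satisfy $\gamma_k<\eta_k$ for all $k<n$.
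\end{lem}
\begin{proof}
The concave function $s\mapsto\min_\gamma(H(\gamma)+s\gamma_k)$ is differentiable at almost every $s$, and at such $s$ all minimizers have the same $k$-th coordinate. By \eqref{e:tilt}, the probability of this last property does not depend on $s$. Hence it is $1$.

Let $d=\eta-\gamma$. We have
$$H(\gamma)+H(\eta)-H(\gamma\wedge\eta)-H(\gamma\vee\eta)=\sum_k\max(-d_{k-1}d_k,0).$$
So the sum vanishes, and $\gamma\wedge\eta$ is a geodesic. Suppose that $k<n$ is the first index with $d_k\leq0$. Then $d_k=0$, and \eqref{e:EL} gives $d_{k+1}=-d_{k-1}<0$. But $\gamma\wedge\eta$ and $\gamma$ agree at $k-1$ and $k$, hence at $k+1$ by \eqref{e:EL}. This is a contradiction.
\end{proof}

\begin{defn}
A number $\chi$ is \emph{admissible} if $\|T_n-\EE T_n\|_p=O(n^{\chi+\eps})$ for all $p\geq1$ and $\eps>0$.
\end{defn}

By Gaussian concentration, $1/2$ is admissible. From now on we fix an admissible $\chi\in[\chi_\alpha,1/2]$ and $\eps\in(0,1/100)$. We set
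\begin{equation}\label{e:exponents}
\xi:=\frac{1+\chi}2,\qquad \omega:=4+\alpha-\frac2\xi,\qquad \theta:=1-\frac{1+\alpha}{\omega}=\frac{3\xi-2}{\xi\omega}.
\end{equation}
Since $\xi\geq\xi_\alpha$, we have $\omega\geq1+\alpha$ and $\xi\omega\geq1$. Thus $0\leq\theta\leq3\xi-2$, and the last inequality is strict if $\xi>\xi_\alpha$.

\begin{defn}
Let
$$\Theta:=\max_{0<k<n}\ \max_{0\leq j\leq3}\ \sup_x\frac{|f_k^{(j)}(x)|}{\log(n+|x|)}.$$
The \emph{good event} $\cG$ is the event that $\Theta\leq1$ and that
$$|T_{i,j}(x,y)-\EE T_{i,j}(x,y)|\leq n^\eps(j-i)^\chi\quad\text{for all }0\leq i<j\leq n\text{ and }|x|,|y|\leq n^2.$$
The event $\cG'$ is defined in the same way, with the bounds $1$ and $n^\eps(j-i)^\chi$ halved.
\end{defn}

\begin{lem}\label{l:good}
The complement of $\cG'$ has negligible probability. If $f\in\cG'$ and $\max_k|h_k|\leq n^{-3}$, then $\tau_hf\in\cG$. On $\cG$, every geodesic from $(0,x)$ to $(n,0)$ with $|x|\leq n$ satisfies
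\begin{equation}\label{e:regular}
|\gamma_j-\gamma_i+(j-i)x/n|\leq n^\eps(j-i)^\xi,\qquad 0\leq i<j\leq n.
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{l:theta}, $\PP[\Theta>1/2]$ is negligible. When $\Theta\leq1$, the same lemma confines the geodesics involved in $\cG$ to $[-2n^2,2n^2]$. The corresponding passage times are then $Cn^2$-Lipschitz in the endpoints, and they change by $O(n^{-2}L)$ under $\tau_h$. The second claim follows. For the first, note that $T_{i,j}(x,y)-\EE T_{i,j}(x,y)$ has the law of $T_{j-i}-\EE T_{j-i}$. We apply Markov's inequality with high moments, and take a union bound over a grid of mesh $n^{-3}$.

Now work on $\cG$. For $i<k<j$, the point $\gamma_k$ minimizes
$$z\mapsto T_{i,k}(\gamma_i,z)+f_k(z)+T_{k,j}(z,\gamma_j).$$
Compare it with the point $z_0$ at time $k$ on the chord from $(i,\gamma_i)$ to $(j,\gamma_j)$. Since $\EE T_{i,j}(x,y)=\EE T_{j-i}+(y-x)^2/2(j-i)$, we get
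$$\frac{(\gamma_k-z_0)^2}{j-i}\leq 4n^\eps(j-i)^\chi+2L,\qquad\text{so}\qquad|\gamma_k-z_0|\leq Cn^{\eps/2}(j-i)^\xi.$$
Hence the mean slopes of $\gamma$ on intervals $I\subset I'$ with $|I'|\leq2|I|$ differ by at most $Cn^{\eps/2}|I|^{\xi-1}$. We sum this along a chain of intervals of doubling length from $[i,j]$ to $[0,n]$. As $\xi\leq3/4$, this gives \eqref{e:regular}.
\end{proof}

For $r>0$, let $\gamma$ and $\eta$ be the geodesics to $(n,0)$ from $(0,0)$ and from $(0,r)$. Define
\begin{gather*}
B=B_r:=T_{0,n}(r,0)-T_{0,n}(0,0)-\frac{r^2}{2n},\qquad d_k=d_k(r):=\eta_k-\gamma_k,\\
N_\ell:=\#\{0<k<n:\ \ell\leq d_k\leq2\ell\}.
\end{gather*}

\begin{prop}\label{p:increment}
For every integer $p\geq2$,
$$\EE B_r^p=p(p-1)\int_0^r\EE\Big[B_s^{p-2}\sum_{k=1}^{n-1}\Big(1-\frac kn\Big)\sigma(d_k(s))\Big]ds.$$
\end{prop}

\begin{prop}\label{p:occupation}
For $0<r\leq n^{\xi+2\eps}$, $1/n\leq\ell\leq n$ and any continuous $w:\RR\to[0,1]$,
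$$\EE[w(B)N_\ell]\leq n^{10\eps}(1+\ell)^\omega\,\EE w(B)+\negl.$$
\end{prop}

\begin{cor}\label{c:moments}
For $p\geq1$ and $0<r\leq n^{\xi+2\eps}$, we have $\|B_r\|_p\leq Cn^{6\eps}(rn^\theta)^{1/2}$.
\end{cor}
\begin{proof}
On $\cG$ we have $0\leq d_k\leq n$. By \eqref{e:kernel},
$$\sum_k\sigma(d_k)\leq C+C\sum_\ell(1+\ell)^{-1-\alpha}N_\ell,$$
where $\ell$ runs over the powers of $2$ in $[1/n,n]$. We also have $N_\ell\leq n$ and
$$(1+\ell)^{-1-\alpha}\min\big(n,(1+\ell)^\omega\big)\leq n^\theta.$$
So Proposition \ref{p:occupation} gives
$$\EE\Big[w(B)\sum_k\sigma(d_k)\Big]\leq n^{11\eps+\theta}\,\EE w(B)+\negl.$$
Let $p$ be even, and take $w(x)=\min(|x|/n,1)^{p-2}$. On $\cG$ we have $|B|\leq n$, and the moments of $B$ are polynomially bounded in $n$. Proposition \ref{p:increment} therefore yields
$$\EE B_r^p\leq Cn^{11\eps+\theta}\int_0^r\EE B_s^{p-2}\,ds+\negl.$$
Induction on $p$ proves the claim for $r\geq n^{-4}$. For smaller $r$, stationarity and Lemma \ref{l:theta} give $\|B_r\|_p\leq r\|\gamma_1\|_p\leq Crn^2\leq C\sqrt r$.
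\end{proof}

\subsubsection{Proof}
\begin{proof}[Proof of Theorem \ref{t:upper}]
The admissible numbers form a closed set. Let $\chi$ be the smallest one in $[\chi_\alpha,1/2]$. Fix an even $p$ and let $r=n^{\xi+2\eps}$. Moving one endpoint at a time, stationarity and time reversal give
$$\|T_{0,n}(r,r)-T_n\|_p\leq2\|B_r\|_p.$$

Restrict the minimum defining $T_n$ to paths in $[-r/3,r/3]$, and the minimum defining $T_{0,n}(r,r)$ to paths in $[2r/3,4r/3]$. By \eqref{e:regular} and translation invariance, this changes each variable by a negligible amount in $L^p$. Let $X$ and $X'$ be the restricted minima, minus their common mean. The costs of two paths, one in each strip, have covariance at most $n\kappa(r/3)$. By Lemma \ref{l:cov},
\begin{align*}
\EE X^p&=\EE[X^{p-1}(X-X')]+\cov(X^{p-1},X')\\
&\leq\|X\|_p^{p-1}\|X-X'\|_p+p\,n\kappa(r/3)\|X\|_p^{p-2}.
\end{align*}
Together with Corollary \ref{c:moments} and \eqref{e:kernel}, this gives
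$$\|T_n-\EE T_n\|_p\leq Cn^{7\eps}\big(n^{(\xi+\theta)/2}+n^{(1-\alpha\xi)/2}\big).$$
As $\eps$ is arbitrary, $\frac12\max(\xi+\theta,1-\alpha\xi)$ is admissible.

Suppose that $\chi>\chi_\alpha$, that is $\xi>\xi_\alpha$. Then $\xi+\theta<4\xi-2$ and $1-\alpha\xi<4\xi-2$. Since $4\xi-2=2\chi$, this contradicts the minimality of $\chi$. So $\chi_\alpha$ is admissible. The bound on the geodesic follows from \eqref{e:regular} on $\cG$, and from Lemma \ref{l:theta} on $\cG^c$.
\end{proof}

\subsection{Proof of the lower bound}
We may now take $\chi=\chi_\alpha$ and $\xi=\xi_\alpha$. Put $t=\lfloor n/2\rfloor$. We need one more auxiliary result, which says that the first step of the geodesic is correlated with its midpoint.

\begin{prop}\label{p:correlation}
We have $\EE[\gamma_t\gamma_1]\geq n^{\chi-10\eps}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:lower}]
Let $\gamma^x$ be the geodesic from $(0,x)$ to $(n,0)$. The processes
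$$X(x):=\gamma^x_t-x(1-t/n),\qquad S(x):=T_{0,n}(x,0)-x^2/2n$$
are jointly stationary, and $S'(0)=-\gamma_1$. Set $q(r):=r^{-1}\EE[X(0)B_r]$. The variables $B_r/r$ are bounded in every $L^p$ at fixed $n$, so $q(r)\to-\EE[\gamma_t\gamma_1]$ as $r\to0$. By stationarity,
$$q(r)-q(2r)=\frac1{2r}\,\EE\big[(X(0)-X(-r))B_r\big].$$

By Lemma \ref{l:order}, $\gamma^0_t-\gamma_t^{-r}$ is nonnegative, and its mean is $r(1-t/n)$. Hence $\|X(0)-X(-r)\|_1\leq2r$. We also have $\|X(0)\|_2\leq n$. Fix $p>2/\eps$. By H\"older's inequality and Corollary \ref{c:moments},
$$|q(r)-q(2r)|\leq \frac{(2r)^{1-2/p}(2n)^{2/p}}{2r}\|B_r\|_p\leq Cn^{7\eps+\theta/2}\,r^{1/2-2/p}.$$
Let $R=n^{\xi-40\eps}$, and sum over $r=R/2,R/4,\dots$. Since $\xi+\theta\leq2\chi$, we find
$$\big|q(R)+\EE[\gamma_t\gamma_1]\big|\leq Cn^{\chi-13\eps}.$$
Proposition \ref{p:correlation} then gives $|q(R)|\geq\frac12n^{\chi-10\eps}$. As $\|B_R\|_2\leq2(\Var T_n)^{1/2}$, it follows that
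$$\|\gamma_t\|_2\,(\Var T_n)^{1/2}\geq\tfrac12R|q(R)|\geq\tfrac14n^{\xi+\chi-50\eps}.$$
Theorem \ref{t:upper} bounds the two factors by $Cn^{\xi+\eps}$ and $Cn^{\chi+\eps}$. Both lower bounds follow, since $\eps$ is arbitrary.
\end{proof}

\section{Proof of auxiliary results}\label{s:aux}

\subsection{Positive temperature}
Geodesics are discontinuous functions of the field, so we regularize them before integrating by parts. For $\beta\geq1$, let $\mu_x$ be the probability measure with density $e^{-\beta(H-T^\beta(x))}$ on paths from $(0,x)$ to $(n,0)$. This defines $T^\beta(x)$, and we put $B^\beta:=T^\beta(r)-T^\beta(0)-r^2/2n$.

Brackets $\langle\cdot\rangle$ denote the average over independent paths $\gamma,\tilde\gamma$ of law $\mu_0$ and $\eta,\tilde\eta$ of law $\mu_r$. Outside such averages, $\gamma$ and $\eta$ are still the geodesics. We always let $\beta\to\infty$ with all other parameters fixed. By Lemma \ref{l:laplace}, $B^\beta\to B$ and the sampled paths converge to the geodesics, with domination.

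Call $V$ \emph{additive} if $V(\gamma)=\sum_{k=1}^{n-1}v_k(\gamma_k)$, and write $\delta V:=V(\eta)-V(\gamma)$. Let $\partial_V$ be the derivative at $s=0$ when $H$ is replaced by $H+sV$. For $F=F(\gamma,\eta)$ and smooth $w$,
\begin{equation}\label{e:derivative}
\partial_V\big(w(B^\beta)\langle F\rangle\big)=w'(B^\beta)\langle F\rangle\langle\delta V\rangle-\beta w(B^\beta)\big\langle F\cdot\big(V(\gamma)-V(\tilde\gamma)+V(\eta)-V(\tilde\eta)\big)\big\rangle .
\end{equation}
If $Z$ is a linear functional of $f$, Gaussian integration by parts reads
\begin{equation}\label{e:IBP}
\EE[Z\Psi]=\EE[\partial_V\Psi],\qquad\text{where }v_k(y)=\EE[Zf_k(y)].
\end{equation}
For $Z=f_k'(x)$, only $v_k(y)=\sigma(y-x)$ is nonzero. When $Z$ depends on the sampled paths, we apply \eqref{e:IBP} to their density, with the paths fixed, and then integrate over the paths.

\begin{proof}[Proof of Proposition \ref{p:increment}]
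By \eqref{e:shear}, $\partial_rB^\beta=\sum_k(1-k/n)\langle f_k'(\eta_k)\rangle$. For a polynomial $w$, \eqref{e:derivative} and \eqref{e:IBP} give
$$\EE[w(B^\beta)\langle f_k'(\eta_k)\rangle]=\EE\big[w'(B^\beta)\langle\sigma(\tilde\eta_k-\eta_k)-\sigma(\gamma_k-\eta_k)\rangle\big]+\beta\,\EE\big[w(B^\beta)\langle\sigma(\tilde\eta_k-\eta_k)\rangle\big].$$
Since $\sigma$ is odd, $\langle\sigma(\tilde\eta_k-\eta_k)\rangle=0$. So the right side equals $\EE[w'(B^\beta)\langle\sigma(\eta_k-\gamma_k)\rangle]$. Take $w(x)=px^{p-1}$, integrate in $r$, and let $\beta\to\infty$.
\end{proof}

\subsection{The tie measure}
The term of \eqref{e:derivative} with a factor $\beta$ records both the smooth motion of a geodesic and its jumps at ties. We represent it by a positive measure on ordered pairs of paths, using path switching in the manner of Karlin and McGregor \cite{KM}.

Let $\gamma,\tilde\gamma$ be independent with law $\mu_x$. Interpolate them between integer times by independent Brownian bridges of variance parameter $1/\beta$. For an excursion interval $e$ of $\tilde\gamma-\gamma$ away from $0$, let $\gamma^e$ be the path equal to $\tilde\gamma$ on $e$ and to $\gamma$ elsewhere.

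Exchanging the two paths on the excursion containing a given integer $k$ preserves their joint law. Indeed, when $f=0$ their sum and difference are independent Brownian bridges, and the exchange reflects one excursion of the difference. Moreover, the exchange leaves $\sum_j(f_j(\gamma_j)+f_j(\tilde\gamma_j))$ unchanged.

\begin{defn}
For fixed $f$, the \emph{tie measure} $\Pi_x$ is $\beta$ times the expected sum of the Dirac masses at $(\gamma^-,\gamma^+)=(\gamma,\gamma^e)$. The sum runs over the excursions $e$ which contain an integer and on which $\tilde\gamma>\gamma$. We keep only integer times, and write $a:=\gamma^+-\gamma^-\geq0$.
\end{defn}

Both marginals of $\Pi_x$ are at most $n\beta\mu_x$. If $A$ is antisymmetric, applying the exchange on $\{\tilde\gamma_k<\gamma_k\}$ gives
\begin{equation}\label{e:switch}
\beta\iint F(\gamma)A(\gamma_k,\tilde\gamma_k)\,d\mu_x\,d\mu_x=\int\big(F(\gamma^+)-F(\gamma^-)\big)A(\gamma_k^+,\gamma_k^-)\,d\Pi_x.
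\end{equation}

For two paths we use $\cP:=\Pi_0\otimes\mu_r+\mu_0\otimes\Pi_r$. This is a measure on triples $(\gamma^-,\gamma^+,\eta)$ or $(\gamma,\eta^-,\eta^+)$, in which one of the two paths has a lower and an upper version. We write $a$ for the difference of these versions. We put $b:=\eta-\gamma^+$ in the first case and $b:=\eta^--\gamma$ in the second. Thus the two versions of $\eta-\gamma$ are $b$ and $a+b$.

Let $\Delta F$ be the value of $F$ for the upper version minus its value for the lower one. For a function $V$ of one path, $\Delta V$ refers to the path which has two versions. By \eqref{e:switch}, formula \eqref{e:derivative} becomes
\begin{equation}\label{e:derivative2}
\partial_V\big(w(B^\beta)\langle F\rangle\big)=w'(B^\beta)\langle F\rangle\langle\delta V\rangle-w(B^\beta)\int\Delta F\,\Delta V\,d\cP.
\end{equation}
From now on, $0<r\leq n^{\xi+2\eps}$.

\begin{defn}
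A triple is \emph{tame} if $f\in\cG$, if $b\geq0$, and if each of its three paths satisfies \eqref{e:EL} up to an error of at most $1/4$, as well as
\begin{equation}\label{e:tame}
|\gamma_j-\gamma_i|\leq n^{3\eps}|j-i|^\xi\qquad\text{for all }i,j.
\end{equation}
\end{defn}

\begin{lem}\label{l:ties}
For $|x|\leq n$, we have $\EE\int a_ta_k\,d\Pi_x=g(t,k)$. Moreover,
$$\limsup_{\beta\to\infty}\EE\int_{\mathrm{not\ tame}}|a|^2\,d\cP=\negl.$$
\end{lem}
\begin{proof}
The first claim is the tilt identity of \cite{SVBO}. Let $X_t(s)$ be the mean of $\gamma_t$ under $\mu_x$ when $H$ is replaced by $H+s\gamma_k$. By \eqref{e:switch}, $-X_t'(0)=\int a_ta_k\,d\Pi_x$. By \eqref{e:tilt}, $\EE X_t(s)=\EE X_t(0)-sg(t,k)$. This proves the identity.

Next we bound the contribution of $\cG^c$. Let $h=g(\cdot,k)$. By \eqref{e:tilt}, $-X_k'(s)$ is the value of $\int a_k^2\,d\Pi_x$ for the field $\tau_{-sh}f$. For $0\leq s\leq n^{-4}$, this field is in $\cG$ whenever $f\in\cG'$. Averaging over $s$, we get
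$$\EE\Big[\un_{\cG^c}\int a_k^2\,d\Pi_x\Big]\leq n^4\,\EE\big[\un_{(\cG')^c}\big(X_k(0)-X_k(n^{-4})\big)\big].$$
As $\beta\to\infty$, the upper limit of the right side is negligible, by the Cauchy--Schwarz inequality and Lemmas \ref{l:good} and \ref{l:theta}.

Finally, there is $\delta>0$, depending on $n$ and $r$, with the following property. For $f\in\cG$, every triple of paths whose costs are within $3\delta$ of the respective minima is tame. Otherwise, take a sequence of counterexamples with $\delta\to0$. Since $\Theta\leq1$, along a subsequence the fields converge in $C^2_{\rm loc}$ and the paths converge to geodesics of the limiting field. The deterministic proofs of Lemma \ref{l:order} and \eqref{e:regular} apply to this field. So the limiting paths satisfy \eqref{e:EL} exactly, they satisfy \eqref{e:tame} strictly for $i\neq j$, and $b_k>0$ for $k<n$. This is a contradiction.

By Lemma \ref{l:laplace} and the bound on the marginals of $\Pi_x$, the contribution of $\cG$ is therefore exponentially small in $\beta$.
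\end{proof}

\subsection{The distance between two geodesics}
Fix $\ell\in[1/n,n]$ and a smooth $w:\RR\to[0,1]$ with bounded derivative. Our error terms will not depend on $w$, so Proposition \ref{p:occupation} for continuous $w$ follows by approximation. We abbreviate $w(B)$ to $w$. Define
\begin{gather*}
\phi(x):=e^{-\max(x,0)/\ell},\qquad\lambda(a,b):=\sigma(a)+\sigma(b)-\sigma(a+b),\\
Q_{t,k}:=\big(\phi(b_t)-\phi(a_t+b_t)\big)\,\lambda(a_k,b_k).
\end{gather*}
For $a,b\geq0$,
\begin{equation}\label{e:lambda}
\lambda(a,b)=a\big(u(a)-u(a+b)\big)+b\big(u(b)-u(a+b)\big)\geq0.
\end{equation}
This is the sign on which the proof rests. It shows that
$$D^\beta_{t,k}:=\EE\Big[w(B^\beta)\int_{\rm tame}Q_{t,k}\,d\cP\Big]\geq0.$$
The next lemma says that, even given $B$, the process $d$ obeys the quadratic variation bound of a nonnegative martingale. The underlying property is close to the demimartingale property of Newman and Wright \cite{NW}.

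\begin{lem}\label{l:martingale}
For $1\leq m<n$,
\begin{gather}
\sum_{t=1}^{n-m}\EE\big[w\,(d_{t+m}-d_t)^2\,\un\{d_t,d_{t+m}\leq4\ell\}\big]\leq Cm\ell^2\,\EE w+\negl,\label{e:QV}\\
\limsup_{\beta\to\infty}\sum_{0<t<k<n}D^\beta_{t,k}\leq\ell\,\EE w+\negl.\label{e:dissipation}
\end{gather}
\end{lem}
\begin{proof}
Let $Z_k:=f_k'(\eta_k)-f_k'(\gamma_k)$ and $F:=\phi(\eta_t-\gamma_t)$. We integrate by parts in $\EE[w(B^\beta)\langle FZ_k\rangle]$. For fixed paths, the covariance of $Z_k$ with $f_k(y)$ is
$$v(y)=\sigma(y-\eta_k)-\sigma(y-\gamma_k).$$
The term containing $w'$ has a factor $v(\tilde\eta_k)-v(\tilde\gamma_k)$. It vanishes as $\beta\to\infty$, because $v(\eta_k)=v(\gamma_k)$. The other term is
$$\beta\,\EE\big[w(B^\beta)\big\langle F\cdot\big(v(\tilde\gamma_k)-v(\gamma_k)\big)+F\cdot\big(v(\tilde\eta_k)-v(\eta_k)\big)\big\rangle\big].$$
Here
$$v(\tilde\gamma_k)-v(\gamma_k)=\sigma(\gamma_k-\tilde\gamma_k)+\sigma(\eta_k-\gamma_k)-\sigma(\eta_k-\tilde\gamma_k)$$
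is antisymmetric in $(\gamma_k,\tilde\gamma_k)$, and equals $\lambda(a_k,b_k)$ at $(\gamma_k^+,\gamma_k^-)$. Likewise, $v(\tilde\eta_k)-v(\eta_k)$ is antisymmetric in $(\eta_k,\tilde\eta_k)$, and equals $-\lambda(a_k,b_k)$ at $(\eta_k^+,\eta_k^-)$. In both cases, multiplying by $\Delta F$ gives $Q_{t,k}$. Since $|Q_{t,k}|\leq Cn|a|^2$ for all triples, \eqref{e:switch} and Lemma \ref{l:ties} yield
\begin{equation}\label{e:sign}
\limsup_{\beta\to\infty}\big|\EE[w\,\phi(d_t)Z_k]-D^\beta_{t,k}\big|=\negl.
\end{equation}
In particular, $\EE[w\,\phi(d_t)Z_k]\geq-\negl$.

By \eqref{e:EL} and $d_n=0$,
$$d_{s+1}-d_s=-d_{n-1}-\sum_{s<k<n}Z_k\leq-\sum_{s<k<n}Z_k.$$
Summing over $t\leq s<t+m$, we obtain
$$\EE[w\,\phi(d_t)(d_{t+m}-d_t)]\leq-\sum_{t<k<n}\EE[w\,\phi(d_t)Z_k]+\negl.$$
For $x,y\geq0$, let $\Phi(x):=\ell(1-e^{-x/\ell})$ and $R(x,y):=\Phi(x)+\phi(x)(y-x)-\Phi(y)$. Summing over $1\leq t\leq n-m$ gives
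$$\sum_t\EE[wR(d_t,d_{t+m})]+\sum_t\sum_{k>t}\EE[w\,\phi(d_t)Z_k]\leq\EE\Big[w\sum_t\big(\Phi(d_t)-\Phi(d_{t+m})\big)\Big]+\negl.$$
The last sum telescopes and is at most $m\ell$. Also $R\geq0$, and $R(x,y)\geq c(x-y)^2/\ell$ on $[0,4\ell]^2$. This proves \eqref{e:QV}. Taking $m=1$ and using \eqref{e:sign} proves \eqref{e:dissipation}.
\end{proof}

\subsection{The time spent at a given distance}

\begin{lem}\label{l:first}
We have $\EE[wN_\ell]\leq CL^4(1+\ell)^2\,\EE w+\negl$.
\end{lem}
\begin{proof}
Fix $f\in\cG$ for which $\gamma$ and $\eta$ are unique, and let $1\leq t\leq n-2$. As $\beta\to\infty$, the part of $\Pi_0\otimes\mu_r$ outside any neighborhood of $(\gamma,\gamma,\eta)$ is exponentially small, together with its moments. Small neighborhoods consist of tame triples.

Write $I_k:=\int a_ta_k\,d\Pi_0\geq0$. Integration by parts in the variable $\gamma_k$ shows that the covariance of $\gamma_t$ and $\partial H/\partial\gamma_k$ under $\mu_0$ is $\beta^{-1}\un_{k=t}$. By \eqref{e:switch},
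$$\un_{k=t}=\int a_t\big(2a_k-a_{k-1}-a_{k+1}+f_k'(\gamma_k^+)-f_k'(\gamma_k^-)\big)d\Pi_0\leq LI_k-I_{k-1}+o(1).$$
Taking $k=t$ and then $k=t+1$ gives $I_{t+1}\geq L^{-2}-o(1)$.

By \eqref{e:lambda}, on a small enough neighborhood of $(\gamma,\gamma,\eta)$,
$$Q_{t,t+1}\geq\tfrac12|\phi'(d_t)|\,\big(u(0)-u(d_{t+1})\big)\,a_ta_{t+1}.$$
Moreover, \eqref{e:EL} gives $d_t+d_{t+2}\leq Ld_{t+1}$. So if $d_t\in[\ell,2\ell]$, then \eqref{e:kernel} implies
$$\liminf_{\beta\to\infty}\int_{\rm tame}Q_{t,t+1}\,d\cP\geq cL^{-4}\ell^{-1}\min(\ell,1)^2.$$
We conclude by Fatou's lemma and \eqref{e:dissipation}. The remaining time $t=n-1$ contributes at most $\EE w$.
\end{proof}

For $\alpha<1$ we need to see the response of the geodesics over many steps. A local shear forces them to rearrange, but it also changes $B$. One geodesic might then simply jump onto the other. Such jumps are invisible to \eqref{e:dissipation}, since $\lambda(a,0)=0$. To remove them, we combine the shear with a shift of the field at scale $\ell$, in the proportion that keeps $B$ fixed.

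\begin{lem}\label{l:second}
Suppose that $\alpha<1$, and let $M\geq1$ be an integer with $n^{3\eps}(10M)^\xi\leq\ell/10$. Then
$$\EE[wN_\ell]\leq C\Big(M+L^2\frac{\ell^{4+\alpha}}{M^2}\Big)\EE w+\negl.$$
\end{lem}
\begin{proof}
Fix a smooth $\zeta:\RR\to[0,1]$, equal to $1$ on $[1,2]$ and supported in $[1/2,3]$. It is enough to bound
$$A:=\sum_{1\leq t\leq n-10M}\EE[w\,\un_\cG\,\zeta(d_t/\ell)].$$
Fix such a $t$, an integer $m\in[M,2M)$, and $x\in[-4n,4n]$. We call $[t,t+10M]$ the \emph{window}. A path satisfying \eqref{e:tame} oscillates by at most $\ell/10$ on the window.
\smallskip

\emph{Step 1: two perturbations.} Let $h_k:=\max(2m-|k-t-3m|,0)$. The additive function associated with $h$ in \eqref{e:tilt} is
$$Y(\gamma)=2\gamma_{t+3m}-\gamma_{t+m}-\gamma_{t+5m}.$$
Write $\dot F$ for the derivative of $F(\gamma+sh,\eta+sh)$ at $s=0$. Since $h_1=0$, \eqref{e:tilt} gives
\begin{equation}\label{e:Y}
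\EE\,\partial_Y\big(w(B^\beta)\langle F\rangle\big)=-\EE\big[w(B^\beta)\langle\dot F\rangle\big].
\end{equation}
Next, define
\begin{gather*}
v(y):=\ell^\alpha\int\kappa(y-z)\,\zeta(z/\ell-10)\,dz,\qquad U(\gamma):=\frac1M\sum_{k=t+1}^{t+M}v(\gamma_k-x),\\
Z:=\frac{\ell^\alpha}M\sum_{k=t+1}^{t+M}\int f_k(x+z)\,\zeta(z/\ell-10)\,dz.
\end{gather*}
By \eqref{e:IBP},
\begin{equation}\label{e:U}
\EE\,\partial_U\big(w(B^\beta)\langle F\rangle\big)=\EE\big[Zw(B^\beta)\langle F\rangle\big].
\end{equation}
Since $\alpha<1$, the integral of $\kappa$ over any interval of length $3\ell$ is at most $C\ell^{1-\alpha}$. Also $\sigma\geq c\ell^{-1-\alpha}$ on $[\ell,13\ell]$. Therefore
\begin{equation}\label{e:v}
|v|\leq C\ell,\qquad|v'|\leq C,\qquad v'\geq c\text{ on }[0,8\ell],\qquad\Var Z\leq C\ell^{2+\alpha}/M.
\end{equation}

\emph{Step 2: an identity.} Let
$$G(\gamma,\eta):=\ell\tanh\Big(\frac{\gamma_{t+2m}-\gamma_t}\ell\Big)\,\zeta\Big(\frac{\gamma_t-x}\ell\Big)\,\zeta\Big(\frac{\eta_t-\gamma_t}\ell\Big)\,\zeta\Big(\frac32+\frac{\delta Y}{n^2}\Big).$$
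The last factor equals $1$ for paths satisfying \eqref{e:tame}. Apply \eqref{e:Y} to $F=G\,\delta U$ and \eqref{e:U} to $F=G\,\delta Y$, subtract, and expand with \eqref{e:derivative2}. As $h$ vanishes up to time $t+M$, the first choice has $\dot F=\dot G\,\delta U$.

The terms containing $w'$ have the factor $\langle G\,\delta U\rangle\langle\delta Y\rangle-\langle G\,\delta Y\rangle\langle\delta U\rangle$, which tends to $0$. For the other terms, set
$$J:=\delta U\,\Delta Y-\delta Y\,\Delta U.$$
Changing version changes $(\delta U,\delta Y)$ by $\pm(\Delta U,\Delta Y)$. So $J$ has the same value for both versions, and
$$\Delta(G\,\delta U)\,\Delta Y-\Delta(G\,\delta Y)\,\Delta U=J\,\Delta G.$$
We obtain
\begin{equation}\label{e:identity}
\EE[w\,\dot G\,\delta U]=-\EE[w\,Z\,G\,\delta Y]+\lim_{\beta\to\infty}\EE\Big[w(B^\beta)\int J\,\Delta G\,d\cP\Big].
\end{equation}
Computing $J$ with a version for which $G\neq0$ shows that $|J\,\Delta G|\leq Cn^2|a|^2$ for all triples. By Lemma \ref{l:ties}, we may restrict the last integral to tame triples, at a negligible cost.
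\smallskip

\emph{Step 3: tame triples.} Let $\pi$ give mass $1/M$ to each of $t+1,\dots,t+M$, and an additional mass $1$ to each of $t+m$, $t+3m$ and $t+5m$. It gives no mass to $t$ or $t+2m$. We claim that on tame triples,
\begin{equation}\label{e:pointwise}
|J\,\Delta G|\leq C\ell^{4+\alpha}\sum_{i\in\{t,t+2m\}}\sum_k\pi_k\,Q_{i\wedge k,\,i\vee k}.
\end{equation}
We may assume that $\Delta G\neq0$. Then $b_t$ or $a_t+b_t$ lies in $[\ell/2,3\ell]$. Each of $a$, $b$ and $a+b$ oscillates by at most $\ell/5$ on the window. So $b\leq4\ell$ and $a+b\geq\ell/4$ there.

Put $\bar a:=\min(a,\ell)$. For $i,k$ in the window,
\begin{equation}\label{e:Qlower}
\phi(b_i)-\phi(a_i+b_i)\geq c\,\bar a_i/\ell,\qquad\lambda(a_k,b_k)\geq c\,\ell^{-2-\alpha}\min(a_k,b_k).
\end{equation}
The second bound follows from \eqref{e:lambda}, because the lower bound on $K''$ gives $u(y)-u(y+\ell/8)\geq c\ell^{-2-\alpha}$ for $0\leq y\leq4\ell$.

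From the definition of $G$, we have $|\Delta G|\leq C(\bar a_t+\bar a_{t+2m})$. By \eqref{e:v} and the oscillation bound, $|\Delta U|+|\Delta Y|\leq C\sum_k\pi_k\bar a_k$. Computing $J$ with the version for which $\eta-\gamma=b$, we get
$$|J\,\Delta G|\leq C(\bar a_t+\bar a_{t+2m})\Big(\sum_k\pi_k\bar a_k\Big)\Big(\sum_k\pi_kb_k\Big).$$
There are two cases.
\begin{itemize}
\item If $b_t\geq\ell/4$, then $b\geq\ell/20$ on the window, so $\min(a,b)\geq c\bar a$ there. We bound the last factor by $C\ell$, and use $\bar a_i\bar a_k\leq C\ell^{3+\alpha}Q_{i\wedge k,i\vee k}$, which follows from \eqref{e:Qlower}.
\item If $b_t<\ell/4$, then $a_t\geq\ell/4$. So $a\geq\ell/20$ and $\min(a,b)\geq cb$ on the window. We bound the product of the first two factors by $C\ell^2$, and use $b_k\leq C\ell^{2+\alpha}Q_{t,k}$, again from \eqref{e:Qlower}.
\end{itemize}
This proves \eqref{e:pointwise}.
\smallskip

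\emph{Step 4: summation.} We integrate \eqref{e:identity} against $dx/\ell$, sum over $t$, and average over $m$. Everything that occurs outside $\cG$ contributes a negligible amount.

Consider the left side on $\cG$. Since $h_t=0$ and $h_{t+2m}=m$,
$$\dot G\geq cM\,\zeta\big((\gamma_t-x)/\ell\big)\,\zeta(d_t/\ell).$$
Where these two cutoffs are nonzero, $\gamma-x$ and $\eta-x$ stay in $[0,8\ell]$ and $d\geq\ell/4$ on the window. There $\delta U\geq c\ell$ by \eqref{e:v}, and elsewhere $\dot G=0$. So the left side contributes at least $cM\ell A$.

In the first term on the right, $|Z|\leq L(\ell^{2+\alpha}/M)^{1/2}$ outside an event of negligible probability. Also $\int|G|\,dx/\ell\leq C\ell\,\zeta(d_t/\ell)$, and
$$\delta Y=2(d_{t+3m}-d_t)-(d_{t+m}-d_t)-(d_{t+5m}-d_t).$$
By the Cauchy--Schwarz inequality and \eqref{e:QV}, this term contributes at most
$$CL\Big(\frac{\ell^{2+\alpha}}M\Big)^{1/2}\ell\,\big(A\cdot M\ell^2\,\EE w\big)^{1/2}+\negl=CL\,\ell^{3+\alpha/2}(A\,\EE w)^{1/2}+\negl.$$

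In the last term, a given triple has $\Delta G\neq0$ only for $x$ in a set of measure at most $5\ell$. After summing \eqref{e:pointwise} over $t$ and averaging over $m$, each $Q_{i,k}$ has coefficient at most $C\ell^{4+\alpha}/M$. Indeed, for the masses $1/M$ of $\pi$, the pair of times and $m$ determine $t$ up to a bounded number of choices. For the three unit masses, the pair of times determines both $t$ and $m$ up to a bounded number of choices. By \eqref{e:dissipation}, this term contributes at most $C\ell^{5+\alpha}M^{-1}\EE w+\negl$.

Altogether,
$$cM\ell A\leq CL\,\ell^{3+\alpha/2}(A\,\EE w)^{1/2}+C\ell^{5+\alpha}M^{-1}\,\EE w+\negl.$$
Hence $A\leq CL^2\ell^{4+\alpha}M^{-2}\,\EE w+\negl$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:occupation}]
Lemma \ref{l:first} suffices if $\ell\leq n^{4\eps}$. It also suffices if $\alpha=1$, since then $\omega\geq2$. In the remaining case, apply Lemma \ref{l:second} with the largest allowed $M$, which is of order $(\ell n^{-3\eps})^{1/\xi}$. By \eqref{e:exponents} and $\xi\geq2/3$, we have $\ell^{4+\alpha}/M^2\leq Cn^{9\eps}\ell^\omega$ and $M\leq\ell^{1/\xi}\leq\ell^\omega$.
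\end{proof}

\subsection{The first step and the midpoint}
\begin{proof}[Proof of Proposition \ref{p:correlation}]
By \eqref{e:EL}, $\gamma_1=-\sum_k(1-k/n)f_k'(\gamma_k)$. By \eqref{e:IBP} and \eqref{e:switch},
$$-\EE\langle\gamma_tf_k'(\gamma_k)\rangle=\beta\,\EE\langle\gamma_t\,\sigma(\gamma_k-\tilde\gamma_k)\rangle=\EE\int a_t\,\sigma(a_k)\,d\Pi_0\geq0.$$
Keeping only the terms $k\leq t$, we get
\begin{equation}\label{e:corr}
\EE[\gamma_t\gamma_1]\geq\frac12\limsup_{\beta\to\infty}\EE\int a_t\sum_{k=1}^t\sigma(a_k)\,d\Pi_0.
\end{equation}
We now use tame triples for $\Pi_0\otimes\mu_1$. They satisfy $a_k\leq W:=2n^{\xi+3\eps}$ and $a_{k+1}\leq La_k+1/2$.

Suppose that $\alpha<1/2$. On tame triples, $\sigma(a_k)\geq cW^{-2-\alpha}a_k$. By \eqref{e:corr} and Lemma \ref{l:ties},
$$\EE[\gamma_t\gamma_1]\geq cW^{-2-\alpha}\sum_{k=1}^tg(t,k)-\negl\geq cn^{2-(2+\alpha)\xi-9\eps}.$$
Since $(4+\alpha)\xi=3$, we have $2-(2+\alpha)\xi=\chi$, as required.

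Suppose now that $\alpha\geq1/2$, so that $\xi=2/3$. On tame triples,
$$\min(a_t,1)\leq CL\sum_{k=1}^t\sigma(a_k)+a_1.$$
This is clear if $a_t\leq1$ or $a_1\geq1$. Otherwise, there is $k\in[1,t)$ with $a_k\leq1<a_{k+1}$. Then $a_k\geq1/(2L)$, and so $\sigma(a_k)\geq c/L$.

We multiply this inequality by $a_t$, use $a_t\min(a_t,1)\geq a_t^2/W$, and integrate. By \eqref{e:corr} and Lemma \ref{l:ties},
$$g(t,t)/W\leq CL\,\EE[\gamma_t\gamma_1]+g(1,t)+\negl.$$
As $g(t,t)\geq n/5$ and $g(1,t)\leq1$, we conclude that $\EE[\gamma_t\gamma_1]\geq n^{1/3-4\eps}$.
\end{proof}

\section{Appendix}
\subsection{A priori bounds}

\begin{lem}\label{l:theta}
For $s\geq1/2$, we have $\PP[\Theta>s]\leq Ce^{-cs^2\log^2n}$. A geodesic between times $0\leq i<j\leq n$ with endpoints in $[-n^2,n^2]$ stays within $Cn^2(1+\Theta)$ of its chord, and within $n\log n$ if $\Theta\leq1$.
\end{lem}
\begin{proof}
By the Borell--TIS inequality, the supremum of $|f_k^{(j)}|$ on a unit interval has Gaussian tails. A union bound over rows and intervals gives the first claim. If $D$ is the largest deviation from the chord, comparing the costs of the geodesic and of the chord gives $D^2/2n\leq2n\Theta\log(2n^2+D)$. The other claims follow.
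\end{proof}

\begin{lem}\label{l:laplace}
Fix $n$, $x$, $p$ and $\delta>0$, and let $T=T_{0,n}(x,0)$. There is $C'$, depending on these parameters, such that for $\beta\geq1$,
\begin{gather*}
\int(1+|\gamma|^p)\,\un\{H(\gamma)>T+3\delta\}\,d\mu_x\leq(2+\Theta)^{C'}e^{-\beta\delta},\\
|T^\beta(x)-T|\leq\delta+C'\beta^{-1}\log(2+\Theta).
\end{gather*}
\end{lem}
\begin{proof}
In this proof, constants may depend on the fixed parameters. Outside a ball of radius $C(1+\Theta)$, we have $H-T\geq c|\gamma|^2$. On twice that ball, the gradient of $H$ is polynomially bounded in $\Theta$. So $\{H\leq T+\delta\}$ has volume at least $(2+\Theta)^{-C}$, and
$$\int(1+|\gamma|^p)e^{-(H-T)}d\gamma\leq(2+\Theta)^C.$$
These two facts give the second bound. They also show that $\mu_x$ has density at most $(2+\Theta)^Ce^{-\beta(H-T-\delta)}$. On $\{H>T+3\delta\}$, we have $\beta(H-T-\delta)\geq\beta\delta+H-T-2\delta$. The first bound follows.
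\end{proof}

\subsection{A Gaussian covariance bound}

\begin{lem}\label{l:cov}
Let $X$ and $X'$ be the centered minima of $H$ over compact sets of paths $\Gamma$ and $\Gamma'$. Suppose that $\cov(H(\gamma),H(\gamma'))\leq s$ for all $\gamma\in\Gamma$ and $\gamma'\in\Gamma'$. Then for even $p\geq2$,
$$\cov(X^{p-1},X')\leq(p-1)\,s\,\EE X^{p-2}.$$
\end{lem}
\begin{proof}
By approximation, we may take $\Gamma$ and $\Gamma'$ finite. The Gaussian covariance formula (see \cite{Cha}) gives
$$\cov(X^{p-1},X')=(p-1)\int_0^1\EE\Big[X^{p-2}\sum_{k=1}^{n-1}\kappa(\gamma_k-\gamma^{(\rho)}_k)\Big]d\rho.$$
Here $\gamma$ is the minimizer in $\Gamma$ for $f$. The path $\gamma^{(\rho)}$ is the minimizer in $\Gamma'$ for $\rho f+\sqrt{1-\rho^2}\,\tilde f$, where $\tilde f$ is an independent copy of $f$. The inner sum is at most $s$, and $X^{p-2}\geq0$.
\end{proof}

\end{document}
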